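\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem*{vojta}{Vojta's inequality}
\numberwithin{equation}{section}

\title{The least common multiple of the values of a cubic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\in\Z[x]$ be irreducible of degree $d\geq 2$. Cilleruelo conjectured that
$\log\lcm(f(1),\dotsc,f(N))\sim(d-1)N\log N$, and proved this for $d=2$.
We prove the conjecture for every cubic, and for every quartic whose Galois
group is the Klein four-group, such as $x^4+1$. We take as given Vojta's
height inequality, a proof of which has recently been announced.
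\end{abstract}
\maketitle

\section{Introduction}

For a polynomial $f\in\Z[x]$, write
\[L_f(N)=\lcm(f(1),f(2),\dotsc,f(N)).\]
When $f(x)=x$, the statement $\log L_f(N)\sim N$ is the prime number theorem.
For other linear $f$, the prime number theorem in progressions gives
$\log L_f(N)\sim c_fN$ \cite{BKS}.

For $f$ an irreducible quadratic, Cilleruelo \cite{Ci} showed in 2011 that
$\log L_f(N)\sim N\log N$. He conjectured that
\begin{equation}\label{eq:conj}
\log L_f(N)\sim(d-1)N\log N
\end{equation}
for every irreducible $f$ of degree $d\geq 2$. The upper bound in
(\ref{eq:conj}) is easy. The lower bound says that a prime $p>N$ seldom divides
two of the values $f(1),\dotsc,f(N)$. For $d=2$, such a prime divides a linear
expression in the two arguments, and so is $O(N)$. Nothing of the kind happens
for $d\geq 3$.

For $d\geq3$, Maynard and Rudnick \cite{MR} proved that
$\log L_f(N)\gg N\log N$, and Sah \cite{Sah} obtained
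$\log L_f(N)\geq(1-o(1))N\log N$. Entin \cite{En} improved the constant for
some special $f$. Rudnick and Zehavi \cite{RZ} proved (\ref{eq:conj}) for almost
all shifts $f(x)-a$, with $a$ growing together with $N$. As far as we know,
(\ref{eq:conj}) has not been obtained for any fixed polynomial of degree
greater than $2$, even with the help of the inequality below.

We will use the following case of Vojta's main conjecture
\cite[Conj.\ 3.4.3]{Vo}.

\begin{vojta}
Let $V$ be a smooth projective variety over $\Q$, with canonical divisor $K_V$.
Let $D$ be a reduced divisor with simple normal crossings, and let
$\lambda_{D,\infty}$ be a Weil function for $D$ at the real place. Let $A$ be a
big divisor and let $\epsilon>0$. Then
\[\lambda_{D,\infty}(P)+h_{K_V}(P)\leq\epsilon h_A(P)+O(1)\]
for all $P\in V(\Q)$ outside a proper Zariski-closed subset of $V$.
\end{vojta}

A proof of Vojta's conjecture has been announced in \cite{OAI}. We have not
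checked that preprint, and so we list the inequality as a hypothesis wherever
it is needed. It enters only through Proposition \ref{prop:gcd}.

\begin{main}
Assume Vojta's inequality. Let $f\in\Z[x]$ be an irreducible cubic. Then
\[\log L_f(N)=(2+o_f(1))\,N\log N.\]
More generally, (\ref{eq:conj}) holds for every irreducible $f$ of degree
$d\geq2$ with the following property:
\begin{itemize}
\item[$(*)$] for any two distinct roots $\alpha,\beta$ of $f$, there are
integers $a,b$, not both zero, such that $a\alpha+b\beta$ has degree at most $3$
over $\Q$.
\end{itemize}
\end{main}

A cubic satisfies $(*)$ with $(a,b)=(1,0)$. A quartic with Galois group
$(\Z/2\Z)^2$ satisfies it with $(a,b)=(1,1)$, since $\alpha+\beta$ is fixed by
the involution that exchanges $\alpha$ and $\beta$. Thus, for instance,
$\log L_f(N)\sim 3N\log N$ for $f(x)=x^4+1$. There are also examples of higher
degree, such as the minimal polynomial of $\sqrt2+\sqrt3+\sqrt5$.

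The proof has two halves. The first deals with the primes $p>N^{1+\epsilon}$,
and works in every degree.

\begin{thm}\label{thm:large}
Assume Vojta's inequality. Let $f\in\Z[x]$ be irreducible of degree $d\geq2$,
and let $\epsilon>0$. There is a $\delta>0$ such that the number of pairs of
distinct integers $1\leq n,m\leq N$ for which $f(n)$ and $f(m)$ have a common
prime factor $p>N^{1+\epsilon}$ is $O_{f,\epsilon}(N^{1-\delta})$.
\end{thm}

Because of the $\epsilon$ in Vojta's inequality, this argument says nothing about
primes of size $N^{1+o(1)}$, and these could a priori account for a positive
proportion of $\log L_f(N)$. The second half, which is unconditional, shows that
they do not.

\begin{thm}\label{thm:roots}
Let $g\in\Z[x]$ be irreducible of degree $2$ or $3$. Let $P\geq2$ and
$1\leq R\leq P^{1/100000}$. The number of primes $P<p\leq2P$ such that
$p\mid g(n)$ for some integer $n$ with $\|n/p\|\leq1/R$ is
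\[O_g\left(\frac{P}{R\log P}\right).\]
\end{thm}

In degree $2$, bounds of this type go back to Hooley \cite{Ho1}. In degree $3$,
Hooley \cite{Ho2} needed an unproved hypothesis on short Kloosterman sums.
Heath-Brown \cite{HB1}, in his work on the largest prime factor of $n^3+2$,
avoided that hypothesis by keeping only those moduli for which an auxiliary
integer factors well. We use his approach and his exponential-sum estimate. An
upper bound, however, has to take in nearly all moduli; this is arranged in
\S\ref{sec:variance}.

We do not prove (\ref{eq:conj}) for polynomials that fail $(*)$. For such an $f$,
the only thing missing is an analogue of Theorem \ref{thm:roots} for $g=f$, with
any positive exponent in place of $1/100000$.

\subsection{Notation}
The letters $p$ and $r$ are reserved for primes. We write $e(x)=e^{2\pi ix}$,
$\log^+x=\log\max(1,x)$, and $\|x\|$ for the distance from $x$ to $\Z$. In a
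fraction $\overline{a}/q$, taken modulo $1$, the bar denotes an inverse modulo $q$.
The {\em square-full part} of a non-zero integer $n$ is the product of the
$p^{v_p(n)}$ with $v_p(n)\geq2$. Implied constants may depend on the polynomials
$f$ and $g$. A bound containing $\varepsilon$ holds for every $\varepsilon>0$,
with a constant depending on $\varepsilon$.

Let $\varrho_f(m)$ be the number of roots of $f$ modulo $m$. For $f$ irreducible,
we use the classical bounds $\varrho_f(p^k)\ll1$ and $\varrho_f(m)\ll m^\varepsilon$,
together with the following consequences of the prime ideal theorem:
\begin{equation}\label{eq:pit}
\sum_{p\leq x}\varrho_f(p)\sim\frac{x}{\log x},\qquad
\sum_{p\leq x}\frac{\varrho_f(p)\log p}{p}=\log x+O(1).
\end{equation}

\section{Reduction to the problem of primes dividing two values}

Let $f\in\Z[x]$ be irreducible of degree $d\geq2$. We may assume that its
coefficients have no common factor. Let $E(N)$ be the number of $1\leq n\leq N$
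such that some prime $p>N$ divides both $f(n)$ and $f(m)$ for some
$1\leq m\leq N$, $m\neq n$.

\begin{lem}\label{lem:reduction}
We have $\log L_f(N)=(d-1)N\log N+O(N+E(N)\log N)$.
\end{lem}
This is the usual first step; compare \cite{Ci} and \cite{MR}.
\begin{proof}
Let $\Pi=\prod_{n\leq N}|f(n)|$, so that $\log\Pi=dN\log N+O(N)$. For $p\leq N$,
\[v_p(\Pi)=\sum_{\substack{k\geq1\\ p^k\ll N^d}}
\left(\frac{N\varrho_f(p^k)}{p^k}+O(1)\right)
=\frac{N\varrho_f(p)}{p}+O\left(\frac{N}{p^2}+\frac{\log N}{\log p}\right).\]
By (\ref{eq:pit}), the primes $p\leq N$ contribute $N\log N+O(N)$ to $\log\Pi$.
Each of them contributes $O(\log N)$ to $\log L_f(N)$, for a total of $O(N)$.

A prime $p>N$ has the same valuation in $\Pi$ as in $L_f(N)$ unless it divides two
of the values. The primes that do so contribute at most $\sum\log|f(n)|$ to
$\log\Pi$, where the sum is over the $n$ counted by $E(N)$.
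\end{proof}

Our task is thus to show that $E(N)=o(N)$. A symmetry of $f$ would produce many
shared primes. The next lemma shows that this does not happen for positive
arguments.

\begin{lem}\label{lem:affine}
There are only $O_f(1)$ pairs of distinct positive integers $(n,m)$ such that
$m=\tau(n)$ for some map $\tau(x)=ux+v$, $u,v\in\Q$, that sends a root of $f$ to a
root of $f$.
\end{lem}
\begin{proof}
Since $f$ is irreducible and $d\geq2$, such a $\tau$ is non-constant and permutes
the roots of $f$. Some iterate of $\tau$ then fixes two points, and so $\tau$ has
finite order. Hence $\tau$ is either the identity or the reflection
$x\mapsto2\sigma-x$, where $\sigma$ is the mean of the roots. The first case gives
$m=n$, and the second gives $n+m=2\sigma$.
\end{proof}

\section{Large common factors of points in a short interval}

By an observation of Silverman \cite{Si}, Vojta's inequality on a blow-up bounds a
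greatest common divisor. Applied to a single pair $(n,m)$, it gives
$\gcd(f(n),f(m))\ll N^{2+\epsilon}$ away from a curve: each of the two variables
costs a factor of $N$. For a cubic, a shared prime $p>N$ is trivially $O(N^2)$, so
this is of no use.

We will instead take $k$ pairs at once, with their first coordinates in one short
interval. These $k$ coordinates together cost little more than one factor of $N$,
and the threshold drops from $N^2$ to about $N^{1+1/k}$. The tuples form a
Cartesian power, which makes the exceptional set easy to handle. (Passing to powers
of a variety is an idea familiar from \cite{CHM}; see also \cite{CE} for a recent use
of Vojta's inequality in a counting problem.)

\begin{prop}\label{prop:gcd}
Assume Vojta's inequality. Let $k\geq1$ and $\epsilon>0$. There is a non-zero
polynomial $\Psi\in\Z[x_1,y_1,\dotsc,x_k,y_k]$ such that, at every integer point where
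$\Psi\neq0$,
\[\sum_{i=1}^k\log\gcd(f(x_i),f(y_i))\leq(1+\epsilon)\,\mathcal{H}+O_{f,k,\epsilon}(1),\]
where
\[\mathcal{H}=\log^+|x_1|+\sum_{i=2}^k\log^+|x_i-x_1|+\sum_{i=1}^k\log^+|y_i|.\]
\end{prop}
\begin{proof}
Embed $\mathbb{A}^{2k}$ in $V_0=(\mathbb{P}^1)^{2k}$ by means of the coordinates
$x_1$, $x_i-x_1$ ($i\geq2$) and $y_i$. Let $D_0=V_0\setminus\mathbb{A}^{2k}$. At an
integer point, $h_{D_0}=\mathcal{H}+O(1)$.

Let $S$ be the blow-up of $\mathbb{A}^2$ along the finite reduced scheme
$f(x)=f(y)=0$. Then $U=S^k$ is smooth, and it is the blow-up of $\mathbb{A}^{2k}$
along the product of the ideals $(f(x_i),f(y_i))$. By resolution of singularities,
there are a smooth projective variety $V$ over $\Q$ and a birational morphism
$\phi:V\to V_0$ such that $\phi^{-1}(\mathbb{A}^{2k})=U$ and $D=V\setminus U$ is a
divisor with simple normal crossings. Let $E_i$ be the closure in $V$ of the
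exceptional divisor coming from the $i$th factor of $U$.

The standard volume form $\omega$ on $\mathbb{A}^{2k}$ has divisor $-2D_0$. Forms with
logarithmic poles along $D_0$ pull back to forms with logarithmic poles along $D$.
Hence
\[F=\dv(\phi^*\omega)+D+\phi^*D_0\]
is effective. Its restriction to $U$ is that of $\sum_iE_i$, since the blow-up of a
smooth point on a surface has discrepancy $1$. Thus
\[K_V+D\sim F-\phi^*D_0,\qquad F\geq E_1+\dotsb+E_k.\]

Since $f$ has no rational roots, an integer point of $\mathbb{A}^{2k}$ lifts to a unique
$P\in U(\Q)$, and $P$ lies outside the support of $F$. As $D\leq\phi^*D_0$, the finite
places contribute $O(1)$ to $h_D(P)$, that is,
$h_D(P)=\lambda_{D,\infty}(P)+O(1)$. Vojta's inequality with the big divisor
$A=\phi^*D_0$ now gives
\[\sum_{i=1}^kh_{E_i}(P)\leq h_F(P)+O(1)\leq(1+\epsilon)\mathcal{H}+O(1)\]
outside a proper closed subset of $V$. The image of that subset meets
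$\mathbb{A}^{2k}$ within some hypersurface $\Psi=0$.

On $U$, the ideal of $E_i$ is generated by $f(x_i)$ and $f(y_i)$. Therefore, on the
compact set $\phi^{-1}(\Z_p^{2k})$, the Weil function of $E_i$ at $p$ equals
$\min(v_p(f(x_i)),v_p(f(y_i)))\log p$ up to a bounded error, and the error is zero
for all but finitely many $p$. The Weil function at the real place is bounded below.
Hence $h_{E_i}(P)\geq\log\gcd(f(x_i),f(y_i))-O(1)$.
\end{proof}

We will also need Heath-Brown's version, for unequal sides, of the bound of Bombieri
and Pila \cite{BP}.

\begin{lem}[{\cite[Thm.\ 15]{HB2}}]\label{lem:boxes}
Let $G\in\Z[x,y]$ be absolutely irreducible of degree $\Delta$, and let $B_1,B_2\geq2$.
Let $T$ be the maximum of $B_1^iB_2^j$ over the monomials $x^iy^j$ occurring in $G$.
The number of integer solutions to $G(x,y)=0$ with $|x|\leq B_1$, $|y|\leq B_2$ is
\[O_{\Delta,\varepsilon}\left(T^\varepsilon
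\exp\left(\frac{\log B_1\log B_2}{\log T}\right)\right).\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:large}]
We may assume that $\epsilon\leq1$ and that $N$ is large. Let $\mathcal{E}$ be the set of
pairs to be counted. Each $f(n)$ has $O(1)$ prime factors greater than $N$, and each
such prime divides at most $d$ of the values. Thus each $n$, and each prime, is
involved in $O(1)$ pairs.

Apply Proposition \ref{prop:gcd} with $k=\lceil8/\epsilon\rceil$ and with $\epsilon/4$
in place of $\epsilon$. Let $\Delta\geq1$ be a bound for the degree of $\Psi$. Let
$0<\theta\leq\epsilon/8$ be a parameter, to be chosen in terms of $d$ and $\Delta$,
and put $H=N^\theta$. Cover $[1,N]$ by $O(N/H)$ intervals $J$ of length $H$, and let
$\mathcal{E}_J=\{(n,m)\in\mathcal{E}:n\in J\}$.

At a point of $\mathcal{E}_J^k$, the left side of the inequality in Proposition
\ref{prop:gcd} exceeds $k(1+\epsilon)\log N$. The right side is at most
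\[(1+\epsilon/4)(1+k\theta+k)\log N+O(1)\leq k(1+\epsilon/4)^2\log N+O(1),\]
which is smaller. Hence $\Psi$ vanishes on $\mathcal{E}_J^k$. If evaluation on
$\mathcal{E}_J$ were injective on the polynomials in $\Q[x,y]$ of degree at most
$\Delta$, its $k$th tensor power would be injective too, and $\Psi$ would be zero. It
follows that $\mathcal{E}_J$ lies on at most $\Delta$ curves $G(x,y)=0$, each
irreducible over $\Q$ and of degree at most $\Delta$.

If $G$ is not absolutely irreducible, or does not involve $y$, its curve contains
$O(1)$ points of $\mathcal{E}_J$. Suppose next that $G$ is absolutely irreducible and
involves $y$, but that its curve is not the graph of a polynomial in $x$. Translate $x$
so that $J\subset[-H,H]$. Then $G$ contains a monomial $x^iy^j$ with $j\geq1$ and
$i+j\geq2$. Lemma \ref{lem:boxes} applies with $HN\leq T\leq N^\Delta$, and bounds the
number of points by $O(N^\varepsilon H^{1/(1+\theta)})=O(HN^{-\theta^2/2})$.

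There remain the graphs $y=g(x)$, with $g\in\Q[x]$ of degree at most $\Delta$. We may
assume that the graph contains $\Delta+1$ points of $\mathcal{E}_J$. By Lagrange
interpolation at these points, there is an integer $1\leq c\leq H^{\Delta(\Delta+1)/2}$
such that $cg$ has integer coefficients of size $N^{O(1)}$. Put
$g^*(x)=c^df(g(x))\in\Z[x]$. A prime dividing both $f(n)$ and $f(m)$, where $m=g(n)$,
divides the resultant of $f$ and $g^*$, which has size $N^{O(1)}$. If the resultant is
non-zero, there are therefore $O(1)$ such primes greater than $N$, and $O(1)$ points.

Summed over $J$, the cases treated so far give $O(N^{1-\theta^2/2})$ pairs. For every
remaining pair, the resultant vanishes. Then $f$ divides $g^*$ in $\Z[x]$ by Gauss's
lemma, and so $f(n)\mid c^df(m)$. Discard the $O(N/H)$ pairs with $n\leq N/H$. For the
others, $\lambda=f(m)/f(n)$ has denominator at most $c^d$ and absolute value $O(H^d)$.
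It thus lies in a set of $O(H^{C})$ non-zero rationals, independent of $J$, where $C$
depends only on $d$ and $\Delta$. We choose $\theta\leq1/(6C)$.

For each $\lambda$, Lemma \ref{lem:boxes} with $B_1=B_2=N$ shows that the curve
$f(y)=\lambda f(x)$ has $O(N^{2/3})$ integer points in $[1,N]^2$, apart from those on
components that are lines defined over $\Q$. Such a line is the graph of a map $\tau$
as in Lemma \ref{lem:affine}, and so contains $O(1)$ points of $\mathcal{E}$. These last
pairs number $O(N^{1/6}\cdot N^{2/3})$ in all. The theorem follows with
$\delta=\theta^2/2$.
\end{proof}

\section{Roots of a congruence along a line}\label{sec:lines}

We now begin the proof of Theorem \ref{thm:roots}. As in \cite{Ho2} and \cite{HB1}, we
replace a prime $p$ and a root $n$ by a small element $\pi$ of the corresponding prime
ideal. When $\pi$ moves along a line, $n/p$ is very close to a rational function of the
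parameter, taken to a modulus $I$ that depends only on the line. In this section we show
that the expected bound holds on every line for which $I$ is small or factors well.

\begin{center}
* * *
\end{center}

Let $\kappa\in\{2,3\}$ be the degree of $g$, and let $\alpha$ be a root. We may assume that
$P$ is large. There are integers $u\neq0$, $v$ such that $u\alpha+v$ is an algebraic
integer of trace zero. Replacing $\alpha$ by $u\alpha+v$ and $n$ by $un+v$ decreases $R$
by at most a bounded factor, and the theorem is trivial for $R$ bounded. We can therefore
assume that
\[g(x)=x^2-A\qquad\text{or}\qquad g(x)=x^3+Ax+B,\qquad A,B\in\Z.\]
Set
\[X=(2P)^{1/\kappa},\qquad\eta=10^{-4},\qquad\text{so that}\quad R\leq X^{\eta/3}.\]
Identify $\Z[\alpha]$ with $\Z^\kappa$ through the basis $1,\dotsc,\alpha^{\kappa-1}$,
and let $\mathcal{B}$ be the set of elements whose coordinates lie in $[-X,X]$.

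Let $p$ and $n$ be as in the theorem. The homomorphism $\Z[\alpha]\to\Z/p\Z$ given by
$\alpha\mapsto n$ has a kernel of index $p$. By Minkowski's theorem, the kernel contains
a non-zero $\pi\in\mathcal{B}$. The norm $\Nm(\pi)$ is a non-zero multiple of $p$ and is
$O(P)$. Thus $\Nm(\pi)=kp$ with $0<|k|\leq K$, where $K$ depends only on $g$.

Let $\mathcal{P}_k$ be the set of all $\pi$ that arise in this way with a given $k$. Since
$\pi$ and $k$ determine $p$, it is enough to fix $k$ and to prove that
\begin{equation}\label{eq:goal}
|\mathcal{P}_k|\ll\frac{X^\kappa}{R\log X}.
\end{equation}

We detect primality by an upper-bound sieve.

\begin{lem}\label{lem:sieve}
There are reals $\lambda_u$, $1\leq u\leq X^\eta$, with $|\lambda_u|\leq1$, such that
$S(\pi)=\sum_{u\mid\Nm(\pi)}\lambda_u$ is non-negative, equals $1$ on $\mathcal{P}_k$, and
satisfies
\[\sum_{\pi\in\mathcal{B}}S(\pi)\ll\frac{X^\kappa}{\log X},\qquad
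\sum_{\pi\in\mathcal{B}}S(\pi)^2\ll X^{\kappa+\varepsilon}.\]
\end{lem}
\begin{proof}
For $u$ square-free, let $\gamma(u)$ be the proportion of $\pi$ modulo $u$ with
$u\mid\Nm(\pi)$. Then $\gamma$ is multiplicative, $\gamma(r)<1$, and
$\gamma(r)=\varrho_g(r)/r+O(r^{-2})$. Take the upper-bound weights of level $X^\eta$ given
by the fundamental lemma \cite[Lemma 6.3]{IK}, for sifting by the primes $K<r<X^\eta$. Then
\[\sum_{\pi\in\mathcal{B}}S(\pi)=(2X)^\kappa\sum_u\lambda_u\gamma(u)+O(X^{\kappa-1+2\eta})
\ll X^\kappa\prod_{K<r<X^\eta}(1-\gamma(r))\ll\frac{X^\kappa}{\log X}\]
by (\ref{eq:pit}). The last claim follows from the divisor bound and $S(0)\leq X^\eta$.
\end{proof}

Cancellation will come from the $q$-analogue of van der Corput's method. The following is
the case of \cite[Thm.\ 2]{HB1} with two differencing steps.

\begin{lem}[Heath-Brown]\label{lem:hb}
Let $q=q_0q_1q_2$ be square-free, with all of its prime factors greater than $12$. Let
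$C,Q\in\Z[t]$ have degree at most $3$. Suppose that there is no prime $r\mid q$ modulo which
$C$ is congruent to $Q$ times a polynomial. Let $h\in\Z$ and $h_0=\gcd(h,q_0)$. Then, for
$T\geq1$ and any interval $J$ of length at most $T$,
\[\sum_{\substack{t\in J\\ \gcd(Q(t),q)=1}}e\left(\frac{hC(t)\overline{Q(t)}}{q}\right)
\ll_\varepsilon q^\varepsilon T\left(\Big(\frac{h_0}{q_0}\Big)^{\frac18}
+\Big(\frac{h_0q_0}{T^2}\Big)^{\frac18}+\Big(\frac{q_1}{T}\Big)^{\frac14}
+\Big(\frac{q_2}{T}\Big)^{\frac12}\right).\]
\end{lem}

By a {\em line} we mean a subset $\Lambda=\{\pi(t)=\pi_0+t\pi_1:t\in J\}$ of $\mathcal{B}$,
where $\pi_0,\pi_1\in\Z[\alpha]$, $\pi_1\neq0$, and $J$ is an interval of integers. Note that
$|J|\leq2X+1$. We call $\Lambda$ {\em good} if there are non-zero integers $I$, $I'$ and
non-zero polynomials $C,Q\in\Z[t]$ with the following properties.
\begin{enumerate}
\item[(a)] $\Nm(\pi(t))=kQ(t)$, and $\deg C<\deg Q$.
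\item[(b)] $|I'|\leq X^{4\eta}$. Every prime that divides $I$ exactly once, and divides the
leading coefficient of $C$ or of $Q$, divides $I'$.
\item[(c)] The square-full part of $I$ is at most $X^{30\eta}$. Moreover, $I=I_0\ell_1\ell_2$,
where $X^{1/4}\leq|I_0|\leq X^{1.81}$, and either $\ell_1=\ell_2=1$ or $\ell_1,\ell_2$ are
primes in $(X^{3/5},4X^{3/5}]$.
\item[(d)] If $\pi(t)\in\mathcal{P}_k$ arises from $p$ and $n$, then $p\nmid I$,
$In\equiv C(t)\pmod p$ and $|C(t)|\leq|I|p/R$.
\end{enumerate}

\begin{prop}\label{prop:line}
If $\Lambda$ is a good line, then
\[|\Lambda\cap\mathcal{P}_k|\ll\frac1R\sum_{\pi\in\Lambda}S(\pi)+X^{1-1/60}.\]
\end{prop}
\begin{proof}
Let $\pi(t)\in\mathcal{P}_k$, so that $p=Q(t)$. By (d) and reciprocity,
\[\frac np\equiv\frac{C(t)\overline{I}}{p}\equiv
-\frac{C(t)\overline{Q(t)}}{I}+\frac{C(t)}{pI}\pmod 1,\]
and so $\|C(t)\overline{Q(t)}/I\|\leq2/R$. A suitable multiple of a Fej\'er kernel gives a
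non-negative function $\Phi(x)=\sum_{|h|\leq R}c_he(hx)$ with $c_h\ll1/R$, such that
$\Phi(x)\geq1$ for $\|x\|\leq2/R$. Hence
\[|\Lambda\cap\mathcal{P}_k|\leq\sum_{\substack{t\in J\\ \gcd(Q(t),I)=1}}S(\pi(t))\,
\Phi\left(\frac{C(t)\overline{Q(t)}}{I}\right).\]
Since $S\geq0$, the term $h=0$ contributes $O(R^{-1}\sum_{\pi\in\Lambda}S(\pi))$. In the other
terms we expand $S$, and are left with the sums
\begin{equation}\label{eq:expsum}
\sum_{\substack{t\in J,\ u\mid kQ(t)\\ \gcd(Q(t),I)=1}}
e\left(\frac{hC(t)\overline{Q(t)}}{I}\right),\qquad 0<|h|\leq R,\quad u\leq X^\eta.
\end{equation}

Write $|I|=sq$, where $q$ is the product of the primes $r>12$ that divide $I$ exactly once and
do not divide $uI'$. Then $\gcd(su,q)=1$, and $s\ll X^{35\eta}$ by (b) and (c). In particular
$\ell_1\ell_2\mid q$. We can thus write $q=q_0\ell_1\ell_2$ with
$X^{1/4-35\eta}\ll q_0\leq X^{1.81}$.

Split (\ref{eq:expsum}) into progressions $t=t_0+sut'$. On each of them, the conditions
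$u\mid kQ(t)$ and $\gcd(Q(t),s)=1$ hold either always or never. If they hold, then, by the
Chinese remainder theorem, the summand is a constant times
$e(\pm h\overline{s}C(t)\overline{Q(t)}/q)$. By (a) and (b), modulo any prime $r\mid q$, the
polynomial $C(t_0+sut')$ in $t'$ is non-zero and has smaller degree than $Q(t_0+sut')$. Lemma
\ref{lem:hb} therefore applies with $T=2X+1$ and $h_0\leq X^\eta$. It bounds the sum over one
progression by
\[\ll X^{1+\varepsilon}\left(X^{(36\eta-1/4)/8}+X^{(\eta-0.19)/8}+X^{-1/10}\right)
\ll X^{1-0.023}.\]
There are $O(X^{36\eta})$ progressions and at most $X^\eta$ values of $u$, while
$\sum_h|c_h|\ll1$. Since $0.023-37\eta>1/60$, the result follows.
\end{proof}

This already settles the quadratic case.

\begin{proof}[Proof of Theorem \ref{thm:roots} for $\kappa=2$]
Write $\pi=x+c\alpha$. There are $O(X^{1-15\eta})$ integers $|c|\leq X$ such that $|c|<X^{1/4}$
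or the square-full part of $c$ exceeds $X^{30\eta}$. They contribute $O(X^{2-15\eta})$ to
$|\mathcal{P}_k|$.

For any other $c$, the $\pi\in\mathcal{B}$ with $k\mid\Nm(\pi)$ form at most $|k|$ disjoint lines
$x=x_0+kt$. These are good, with $I=I_0=c$, $I'=k$, $C=-x$ and $Q=(x^2-Ac^2)/k$; the congruence
in (d) is just $x+cn\equiv0\pmod p$. Summing Proposition \ref{prop:line} over these $O(X)$ lines
and using Lemma \ref{lem:sieve}, we obtain (\ref{eq:goal}).
\end{proof}

\section{Typical factorisations of the modulus: a variance bound}\label{sec:variance}

From now on, $g(x)=x^3+Ax+B$. The modulus $I$ attached to a line will be of size about $X^3$,
and most lines will fail condition (c). We cannot discard them, since the set $\mathcal{P}_k$ is
so sparse that it might lie entirely on such lines. However, we are free to choose the direction
of the line through $\pi$. We will try $X^\eta$ directions, and show that the corresponding moduli
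factor almost independently of one another. It will follow that nearly every $\pi$ has its fair
share of good directions, with a power saving in the number of exceptions.

\begin{center}
* * *
\end{center}

Let $G(b,c)=b^3+Abc^2+Bc^3$. As $g$ is irreducible, $G$ has no zeros in $\Z^2$ other than $(0,0)$.

\begin{lem}\label{lem:identity}
Let $\xi=x+b\alpha+c\alpha^2\in\Z[\alpha]$. Then, in $\Z[\alpha]$,
\[G(b,c)\,\alpha\equiv-cx^2-(b^2-Ac^2)x-2Bbc^2\pmod\xi.\]
\end{lem}
\begin{proof}
We have $\xi^2=x'+b'\alpha+c'\alpha^2$, where
\[x'=x^2-2Bbc,\qquad b'=2xb-2Abc-Bc^2,\qquad c'=b^2+2xc-Ac^2.\]
Since $bc'-cb'=G(b,c)$, we get $c'\xi-c\xi^2=G(b,c)\alpha-(cx'-c'x)$. The expression in the
statement is $cx'-c'x$.
\end{proof}

Let $Y=\lfloor X^\eta\rfloor$. For $\pi=x_0+x_1\alpha+x_2\alpha^2$ and $1\leq j\leq Y$, we will apply
Lemma \ref{lem:identity} to $\xi=(j+\alpha)\pi$. The coefficients of $\alpha$ and $\alpha^2$ in this
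element are
\[b_j=x_0+jx_1-Ax_2,\qquad c_j=x_1+jx_2.\]
The kernel of the map $\pi\mapsto(b_j,c_j)$ is generated by
\begin{equation}\label{eq:omega}
\omega_j=j^2+A-j\alpha+\alpha^2,\qquad\text{and}\qquad(j+\alpha)\,\omega_j=\Nm(j+\alpha)=-g(-j).
\end{equation}

Put $M=X^{3/5}$ and $L=M^2$. Let $\mathcal{L}$ be the set of pairs $(\ell,\nu)$, where
$\ell=\ell_1\ell_2$ for primes $M<\ell_1\leq2M<\ell_2\leq4M$, and $\nu$ is a root of $g$ modulo
$\ell$. Then $|\mathcal{L}|\ll L$ and, by (\ref{eq:pit}),
\[\mu:=\sum_{(\ell,\nu)\in\mathcal{L}}\frac1\ell\asymp\frac{1}{(\log X)^2}.\]
Define
\[w^*(b,c)=|\{(\ell,\nu)\in\mathcal{L}:b\equiv\nu c\ (\mathrm{mod}\ \ell)\}|.\]
Let $w=w^*$ away from the origin, and $w(0,0)=0$. Every $\ell$ counted here divides $G(b,c)$, and so
\begin{equation}\label{eq:wbound}
w(b,c)\ll(1+|b|+|c|)^\varepsilon.
\end{equation}
Finally, let
\[W(\pi)=\frac1Y\sum_{j=1}^Yw(b_j,c_j).\]

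\begin{prop}\label{prop:variance}
We have $\sum_{\pi\in\mathcal{B}}(W(\pi)-\mu)^2\ll X^{3-\eta+\varepsilon}$.
\end{prop}
The moduli $\ell$ are larger than the sides of $\mathcal{B}$, so we must make use of the average
over $\ell$.
\begin{proof}
Fix a non-negative Schwartz function $\psi$ on $\mathbb{R}^3$, at least $1$ on $[-1,1]^3$, whose
Fourier transform is supported in $[-1,1]^3$. Our sum is at most $Y^{-2}\sum_{j,j'}V_{j,j'}$, where
\[V_{j,j'}=\sum_{\pi\in\Z^3}\psi(\pi/X)\,(w(b_j,c_j)-\mu)\,(w(b_{j'},c_{j'})-\mu).\]
By (\ref{eq:wbound}), $V_{j,j}\ll X^{3+\varepsilon}$. It is therefore enough to show that
$V_{j,j'}\ll X^{2.9+4\eta+\varepsilon}$ for $j\neq j'$.

The subgroups $\Z\omega_j$ and $\Z\omega_{j'}$ meet only at $0$. Thus replacing $w$ by $w^*$ changes
$V_{j,j'}$ by $O(L^2+LX^{1+\varepsilon})$, which is acceptable. Now
\[w^*(b,c)-\mu=\sum_{(\ell,\nu)\in\mathcal{L}}\frac1\ell\sum_{a=1}^{\ell-1}
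e\left(\frac{a(b-\nu c)}{\ell}\right).\]
Write $s=a/\ell$ and $t=a\nu/\ell$. As a function of $\pi$, the exponential $e(sb_j-tc_j)$ has
frequency $(s,\,js-t,\,-As-jt)$. By Poisson summation, the modified $V_{j,j'}$ is
$O(X^3L^{-2}\mathcal{N})$, where $\mathcal{N}$ is the number of pairs of triples $(\ell,\nu,a)$,
$(\ell',\nu',a')$ with
\begin{equation}\label{eq:close}
\|s-s'\|\leq\frac1X,\quad\|js-t-j's'+t'\|\leq\frac1X,\quad\|A(s-s')+jt-j't'\|\leq\frac1X.
\end{equation}

Let $i=j-j'$. Eliminating $s',t'$ from (\ref{eq:close}), and then $s,t$, we find that
\[\|i(t+j's)\|\ll Y^2/X,\qquad\|i(t'+js')\|\ll Y^2/X.\]
In other words, there are integers $u,u'\ll U:=Y^2L/X$ such that
\begin{equation}\label{eq:uu}
ia(\nu+j')\equiv u\pmod\ell,\qquad ia'(\nu'+j)\equiv u'\pmod{\ell'}.
\end{equation}
A prime factor of $\ell$ dividing $i(\nu+j')$ would divide $ig(-j')$, which is non-zero and smaller
than $M$ in absolute value. Hence $i(\nu+j')$ is invertible modulo $\ell$, and $a$ is determined by
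$\ell$, $\nu$ and $u$. There are thus $O(LU)$ possibilities for $(\ell,\nu,a)$.

Fix one of them. By Dirichlet's theorem, we can choose $1\leq m\leq X^{1/2}$ with
$\|ms\|\leq X^{-1/2}$. Then $\|ms'\|\leq2X^{-1/2}$ by (\ref{eq:close}), and so
$ma'\equiv v\pmod{\ell'}$ for some integer $v\ll LX^{-1/2}$. Since $m<M$, it is invertible modulo
$\ell'$. Thus $v\neq0$, and $a'$ is determined by $\ell'$ and $v$. Multiplying the second congruence
in (\ref{eq:uu}) by $m$, we get $iv\nu'\equiv mu'-ijv\pmod{\ell'}$. Therefore $\ell'$ divides the
non-zero integer $G(mu'-ijv,iv)$. Given $u'$ and $v$, this leaves $O(X^\varepsilon)$ possibilities
for $(\ell',\nu',a')$.

Altogether, $\mathcal{N}\ll LU\cdot U\cdot LX^{-1/2+\varepsilon}$, and
\[X^3L^{-2}\mathcal{N}\ll Y^4L^2X^{1/2+\varepsilon}\ll X^{2.9+4\eta+\varepsilon}.\qedhere\]
\end{proof}

The other requirements in (c) exclude few lines.

\begin{lem}\label{lem:rare}
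Let $Z\ll X^{1+\eta}$. There are $O(X^{2-2\eta})$ pairs $(b,c)\neq(0,0)$ with $|b|,|c|\leq Z$ such that
either $|G(b,c)|<X^{3/2}$ or the square-full part of $G(b,c)$ exceeds $X^{30\eta}$.
\end{lem}
\begin{proof}
If $|G(b,c)|<X^{3/2}$, then $|b-\alpha'c|<X^{1/2}$ for some root $\alpha'$ of $g$. This gives
$O(X^{3/2+\eta})$ pairs. There are $O(Z^2X^{-4\eta})$ pairs with $y=\gcd(b,c)>X^{4\eta}$.

For the rest, write $(b,c)=y(b',c')$. The square-full part of $G(b,c)$ is at most $y^4$ times the
square-full part $u$ of $G(b',c')$. Hence $X^{14\eta}<u\ll Z^3$. Given $u$, the primitive vector
$(b',c')$ lies in one of the $\varrho_g(u)\ll X^\varepsilon$ lattices $b'\equiv\nu c'\pmod u$, where
$g(\nu)\equiv0\pmod u$. A lattice of determinant $u$ contains $O(Z^2/(y^2u)+1)$ primitive vectors of
$\Z^2$ in the square $[-Z/y,Z/y]^2$. There are $O(\sqrt{x})$ square-full integers up to $x$. Summing
over $u$ and over $y\leq X^{4\eta}$, we get
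$O(X^\varepsilon(Z^2X^{-7\eta}+X^{4\eta}Z^{3/2}))$ pairs.
\end{proof}

\section{Primes just above $N$. Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:roots} for $\kappa=3$]
By Proposition \ref{prop:variance}, only $O(X^{3-\eta+\varepsilon})$ elements $\pi\in\mathcal{B}$ have
$W(\pi)<\mu/2$. Hence
\begin{equation}\label{eq:cover}
|\mathcal{P}_k|\leq\frac{2}{\mu Y}\sum_{j=1}^Y\sum_{\pi\in\mathcal{P}_k}w(b_j,c_j)
+O(X^{3-\eta+\varepsilon}).
\end{equation}
Fix $j$, and group the $\pi\in\mathcal{B}$ according to the value $(b,c)$ of $(b_j,c_j)$. We have
$b,c\ll X^{1+\eta}$. Each group is an arithmetic progression with difference $\omega_j$ and $O(X)$
terms. By (\ref{eq:wbound}), the pairs in Lemma \ref{lem:rare} contribute $O(X^{3-2\eta+\varepsilon})$
to the inner sum in (\ref{eq:cover}).

Take any other pair $(b,c)$ with $w(b,c)>0$. Then $c\neq0$, since otherwise $G(b,c)=b^3$ would be
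square-full. The elements of its group with $k\mid\Nm(\pi)$ form at most $|k|$ disjoint lines
$\pi(t)=\pi_0+tk\omega_j$. We claim that these lines are good. By (\ref{eq:omega}),
\[(j+\alpha)\pi(t)=x(t)+b\alpha+c\alpha^2,\qquad x(t)=x(0)+I't,\qquad I':=-kg(-j).\]
Here $0<|I'|\ll X^{3\eta}$. Set
\[I=G(b,c),\quad Q(t)=\frac{\Nm(\pi(t))}{k},\quad C(t)=-cx(t)^2-(b^2-Ac^2)x(t)-2Bbc^2.\]

The polynomial $Q$ has integer coefficients, degree $3$ and leading coefficient $(I')^2$. The
polynomial $C$ has degree $2$ and leading coefficient $-c(I')^2$. A prime dividing both $c$ and $I$
divides $b$, and then its cube divides $I$. This proves (a) and (b).

Since $w(b,c)>0$, the integer $I$ has a factor $\ell=\ell_1\ell_2$ with $(\ell,\nu)\in\mathcal{L}$ for
some $\nu$. As $X^{3/2}\leq|I|\ll X^{3+3\eta}$, we have $X^{0.3}\ll|I/\ell|\ll X^{1.8+3\eta}$. This
proves (c).

Lastly, let $\pi(t)\in\mathcal{P}_k$ arise from $p$ and $n$. The homomorphism $\alpha\mapsto n$ to
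$\Z/p\Z$ kills $(j+\alpha)\pi(t)$, so Lemma \ref{lem:identity} gives $In\equiv C(t)\pmod p$. We have
$p\nmid I$, because $p>X^3/2$ exceeds both $\ell$ and $|I/\ell|$. Moreover, $C(t)\ll X^{3+3\eta}$, which
is much smaller than $|I|p/R$. This proves (d).

We may thus apply Proposition \ref{prop:line} to each of these $O(X^{2+2\eta})$ lines. The weight
$w(b_j,c_j)$ is constant on each of them, and so
\[\sum_{\pi\in\mathcal{P}_k}w(b_j,c_j)\ll\frac1R\sum_{\pi\in\mathcal{B}}S(\pi)w(b_j,c_j)+X^{3-\eta}.\]
Insert this into (\ref{eq:cover}). By the Cauchy--Schwarz inequality, Lemma \ref{lem:sieve} and
Proposition \ref{prop:variance},
\[\begin{aligned}
|\mathcal{P}_k|&\ll\frac1R\sum_{\pi\in\mathcal{B}}S(\pi)
+\frac{1}{\mu R}\sum_{\pi\in\mathcal{B}}S(\pi)\,|W(\pi)-\mu|+X^{3-\eta+\varepsilon}\\
&\ll\frac{X^3}{R\log X}+X^{3-\eta/2+\varepsilon}.
\end{aligned}\]
Since $R\leq X^{\eta/3}$, this is (\ref{eq:goal}).
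\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $f$ satisfy $(*)$. By Lemma \ref{lem:reduction}, we must show that $E(N)=o(N)$. Fix
$0<\epsilon\leq10^{-5}$. By Theorem \ref{thm:large}, the primes $p>N^{1+\epsilon}$ contribute $o(N)$
to $E(N)$.

Suppose that $N<p\leq N^{1+\epsilon}$ and that $p$ divides $f(n)$ and $f(m)$, where $1\leq n,m\leq N$
and $n\neq m$. Let $\mathfrak{p}$ be a prime above $p$ in the splitting field of $f$. For $N$ large, $p$
does not divide the leading coefficient of $f$. Hence $n\equiv\alpha$ and $m\equiv\beta$ modulo
$\mathfrak{p}$ for some roots $\alpha$, $\beta$ of $f$. These roots are distinct, since
$n\not\equiv m\pmod p$. There are $O(1)$ choices for $(\alpha,\beta)$; fix one. Let $a,b$ be as in
$(*)$, and let $g\in\Z[x]$ be the minimal polynomial of $a\alpha+b\beta$. Then
\[p\mid g(an+bm),\qquad|an+bm|\leq(|a|+|b|)N.\]
Recall that each prime $p>N$ accounts for at most $d$ values of $n$.

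Suppose first that $g$ is linear. If $g(an+bm)\neq0$, then $p\ll N$, and there are $O(N/\log N)$ such
primes. If $g(an+bm)=0$, then $an+bm=a\alpha+b\beta$. Here $b\neq0$, as $\alpha$ is irrational. Thus
$m=\tau(n)$ for a rational affine map $\tau$ with $\tau(\alpha)=\beta$, and Lemma \ref{lem:affine}
leaves $O(1)$ pairs.

Suppose now that $g$ has degree $2$ or $3$. Cover $(N,N^{1+\epsilon}]$ by $O(1+\epsilon\log N)$ intervals
$(P,2P]$ with $N\leq P\leq N^{1+\epsilon}$. In each of them, apply Theorem \ref{thm:roots} with
\[R=\max\left(1,\frac{P}{(|a|+|b|)N}\right)\leq P^\epsilon.\]
It shows that each interval contains $O(N/\log N)$ of our primes.

We conclude that $\limsup_{N\to\infty}E(N)/N\ll\epsilon$, with an implied constant depending only on $f$.
Letting $\epsilon\to0$ completes the proof.
\end{proof}

\end{document}
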